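\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{introA}{Theorem 4.1}
\newtheorem*{introB}{Theorem 5.1}

\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\LL{{\mathbb L}}
\def\OO{{\mathcal O}}
\def\JJ{{\mathcal J}}
\def\TT{{\mathcal T}}
\def\HH{{\mathcal H}}
\def\DD{{\mathfrak D}}
\def\hh{{\mathfrak h}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Picard curves and a question of Clemens]
{The Harmonic Volumes of Picard Curves and a Question of Clemens}
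\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth plane quartic $C$ can be algebraically equivalent to $C^-$
in its Jacobian, with integer coefficients. This answers a question of Clemens in
the negative. By computing harmonic volumes, we find the exact order of $C-C^-$
modulo algebraic equivalence for every Picard curve. We also obtain examples
without automorphisms and examples of genus $4$.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective complex curve of genus $g\geq 3$, embedded in its
Jacobian $J$, and let $X^-$ be its image under $-1$. The Ceresa cycle $X-X^-$
defines an element of the Griffiths group $\Griff_1(J)$ of homologically trivial
$1$-cycles modulo algebraic equivalence. If $X$ is hyperelliptic, then $X^-$ is a
translate of $X$ and this element is zero. Clemens asked whether the converse
holds in genus $3$; see \cite[Question 8.5]{Hain} and \cite[\S1]{BLLS}. We prove
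that it does not.

A Picard curve is a smooth plane quartic $y^3=f(x)$, where $f$ is a polynomial of
degree $4$. No such curve is hyperelliptic. Put $\omega=e^{2\pi i/3}$ and
$E=\C/\Z[\omega]$. Our main theorem concerns cycles with integer coefficients.

\begin{introA}
Let $C$ be a Picard curve and $J$ its Jacobian.
\begin{enumerate}
\item The order of $C-C^-$ in $\Griff_1(J)$ is $1$ or $3$.
\item If there is a morphism $C\to E$ of degree $\equiv 1\bmod 3$, then $C$ is
algebraically equivalent to $C^-$.
\item If $J$ is not of CM type, then the converse of $(2)$ holds.
\end{enumerate}
\end{introA}

The remaining curves, those of CM type, are decided by Proposition \ref{conic} in
terms of their periods. The curves in (2) form a dense subset of the moduli space
of Picard curves. They include the family
$$
y^3=\bigl((x+\lambda)^2-9\bigr)(3\lambda x^2-8x+\lambda),\qquad
\lambda(\lambda^2-4)(3\lambda^2-16)\neq0 .
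$$
For instance, $y^3=(x-2)(x+4)(3x^2-8x+1)$ is a counterexample to Clemens'
question.

Ceresa \cite{Ce} proved that $X-X^-$ is not algebraically trivial for very general
$X$. B. Harris \cite{H-1} identified its Abel--Jacobi image with twice the
harmonic volume $I$, and used this to treat the Fermat quartic \cite{H-2}. On
hyperelliptic curves $2I$ vanishes, and Tadokoro \cite{T} computed the $2$-torsion
invariant $I$ itself. Non-hyperelliptic curves whose Ceresa cycle has torsion
Abel--Jacobi image were found by Bisogno, Li, Litt and Srinivasan \cite{BLLS} and
by Beauville \cite{B-2}, who recorded the existence of a non-hyperelliptic curve
with algebraically trivial Ceresa cycle as an open problem. Beauville and Schoen
\cite{BS} then proved that the Ceresa cycle of $y^3=x^4+x$ is zero in
$\Griff_1(J)\otimes\Q$. Qiu and Zhang \cite{QZ} gave examples where it is torsion
in the Chow group. The work closest to ours is that of Laga and Shnidman
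\cite{LS-1,LS-2}, who proved that it is zero in $\Griff_1(J)\otimes\Q$ for every
Picard curve.

All these vanishing theorems hold up to torsion, and the torsion is really
present. By Theorem \ref{main} the order is $3$ for a very general Picard curve.
It is also $3$ for the curve of Beauville and Schoen (Corollary \ref{BScurve}).

The proof has two steps. The first is topological. We deform the Abel--Jacobi map,
equivariantly for the automorphism of order $3$, to a map onto a chain of three
tori. This gives an exact formula for $2I$ on a lattice of rank $12$ (Theorem
\ref{volume}). As in \cite{T}, the values are torsion and do not depend on the
curve. In the second step we locate the transcendental lattice of $J$ inside this
lattice. It does depend on the curve, and for suitable curves $2I$ vanishes on it.
The theorem of Merkurjev and Suslin turns this vanishing into an algebraic
equivalence.

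The phenomenon is not confined to curves with automorphisms, nor to genus $3$.

\begin{introB}
There are infinitely many curves $X$ of each of the following kinds such that $X$
is algebraically equivalent to $X^-$:
\begin{enumerate}
\item non-hyperelliptic curves of genus $4$;
\item curves of genus $3$ with trivial automorphism group.
\end{enumerate}
\end{introB}

One may also ask Clemens' question for rational equivalence. Shnidman and Sweeting
\cite{SS} give evidence for that version, by proving that certain Picard curves
have Ceresa cycles of order divisible by $3$ in the Chow group. We do not settle
it. Indeed Theorem \ref{volume} shows that $2I\neq0$ for every Picard curve.

\tableofcontents

\section{Preliminaries}
This section recalls the harmonic volume and gives a condition under which it
determines the order of the Ceresa cycle. Cycles on varieties have integer
coefficients. Motives and cycles on motives have rational coefficients.

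For a smooth projective variety $Y$, let $\JJ(Y)=H_3(Y;\R)/H_3(Y;\Z)$ be the real
torus underlying the intermediate Jacobian for $1$-cycles, and let
$\Phi:\CH_1(Y)_{\rm hom}\to\JJ(Y)$ be the Abel--Jacobi map. Let
$N(Y)\subset H_3(Y;\Q)$ be the sum of the images of $H_1(B;\Q)$ under all families
of $1$-cycles on $Y$ parametrized by smooth projective curves $B$. It is a Hodge
substructure and is annihilated by holomorphic $3$-forms. The subtorus
$A(Y)\subset\JJ(Y)$ spanned by $N(Y)$ is the image of the group
$\CH_1(Y)_{\rm alg}$ of algebraically trivial cycles.

Let $X$ be a curve and $H=H_1(X;\Z)$. Then $J=H_\R/H$ and $H_k(J;\Z)=\Lambda^kH$.
Let $\theta\in\Lambda^2H$ be the class of $X$. Integration of invariant $3$-forms
over a smooth $3$-chain $\Gamma$ in $J$ defines $\vol(\Gamma)\in\Lambda^3H_\R$.
For any smooth map $p:X\to J$, holomorphic or not, put
$$
\nu(p)=\vol(\Gamma)\in\JJ(J),\qquad\text{where }\ \partial\Gamma=p_*X-(-p)_*X .
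$$
Since $-1$ changes the sign of invariant $3$-forms, a homotopy $U$ from $p_0$ to
$p_1$ gives
\begin{equation}\label{homotopy}
\nu(p_1)-\nu(p_0)=2\vol\bigl(U_*([0,1]\times X)\bigr).
\end{equation}
In particular $\nu(p+a)=\nu(p)+2a\wedge p_*[X]$ for $a\in J$.

Let $u:X\to J$ be the Abel--Jacobi map given by a divisor of degree one, and put
$\nu(X)=\nu(u)=\Phi(X-X^-)$. A change of the divisor changes $\nu(X)$ by an element
of $\theta\wedge J$. We may view $\nu(X)$ as a homomorphism $H^3(J;\Z)\to\R/\Z$.
On the classes which annihilate $\theta\wedge H$ it is $2I$, twice the harmonic
volume \cite{H-1,P}. We normalize the sign of $I$ by this equality, and use no
other description of $I$.

If $\beta\in\Lambda^2H$ is a Hodge class, then a multiple of $\beta$ is the class
of an algebraic cycle. Translating that cycle, we obtain
\begin{equation}\label{hodge}
\beta\wedge H\subset N(J),\qquad \beta\wedge J\subset A(J).
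\end{equation}

On torsion cycles of codimension $2$, Bloch's map is injective
(\cite[\S18]{MS}, \cite{CTSS}), and on the homologically trivial ones it agrees
with $\Phi$ \cite[Proposition 3.7]{Bl}. The next lemma is a standard consequence.

\begin{lem}\label{threefold}
Let $Y$ be a smooth projective threefold, and let $z\in\CH_1(Y)_{\rm hom}$ have
finite order in $\Griff_1(Y)$. Then this order equals the order of $\Phi(z)$ in
$\JJ(Y)/A(Y)$.
\end{lem}
\begin{proof}
It suffices to prove that $z$ is algebraically trivial if $\Phi(z)\in A(Y)$. The
group $\CH_1(Y)_{\rm alg}$ is divisible. So after subtracting an algebraically
trivial cycle we may assume that $z$ is torsion in $\CH_1(Y)$. There are a product
of Jacobians $P$ and a homomorphism $\gamma:P\to\CH_1(Y)_{\rm alg}$ such that
$\Phi\gamma:P\to A(Y)$ is a surjection of tori. It is then surjective on torsion
points. Take a torsion point $x\in P$ with $\Phi\gamma(x)=\Phi(z)$. The cycle
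$z-\gamma(x)$ is torsion and is killed by $\Phi$, so it is zero.
\end{proof}

We use covariant Chow motives and write $\LL$ for the Lefschetz motive. There is a
decomposition $\hh(J)=\bigoplus_k\hh_k(J)$, functorial for homomorphisms, with
$\hh_k(J)=\Sym^k\hh_1(J)$ and $\hh_1(J)=\hh_1(X)$ \cite{DM,Ku}. Let $c(X)$ be the
component of $u_*X$ in $\CH_1(\hh_3(J))$. All our motives are summands of sums of
twisted motives of products of curves. For these we have the following fact.
\begin{equation}\label{split}
\text{A morphism which is surjective on homology has a section.}
\end{equation}
Indeed, modulo homological equivalence they form a semisimple category
\cite{Li,J}, and their homologically trivial endomorphisms are nilpotent
\cite{Ki}. The next argument is due to Laga and Shnidman \cite{LS-2}.

\begin{lem}\label{motive}
Let $M$ be a summand of $\hh_3(J)$ whose homology lies in $N(J)$. Then every
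element of $\CH_1(M)$ is algebraically trivial.
\end{lem}
\begin{proof}
There are curves $B_k$ and a morphism $\bigoplus_k\hh_1(B_k)\otimes\LL\to M$ which
is surjective on homology. By (\ref{split}), every element of $\CH_1(M)$ is the
image of divisors of degree zero on the $B_k$.
\end{proof}

\begin{prop}\label{criterion}
Let $X$ be a curve of genus $g\geq3$ with a morphism $\varphi:X\to\PP^1$ of degree
$3$. Suppose that $c(X)$ is zero in $\Griff_1(J)\otimes\Q$. Then the order of
$X-X^-$ in $\Griff_1(J)$ equals the order of $\nu(X)$ in $\JJ(J)/A(J)$.
\end{prop}
\begin{proof}
If $g=3$, then $\CH_1(\hh_k(J))=0$ unless $k=2,3,4$ \cite{B-1}. Hence
$X-X^-=2c(X)$ up to torsion, and Lemma \ref{threefold} applies to $J$.

In general we pass to the third symmetric product $Y=X^{(3)}$. Fix $o\in X$ and let
$\pi:Y\to J$ be the Abel--Jacobi map based at $3o$. Let $Z_1$ and $Z_2$ be the
direct images of $X$ under $x\mapsto x+2o$ and
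$x\mapsto\varphi^*\varphi(x)-x+o$. They map to translates of $X$ and $X^-$. Let
$\ell\subset Y$ be the rational curve formed by the fibres of $\varphi$. The group
$H_2(Y;\Z)$ is free of rank $\binom{2g}{2}+1$ \cite{Mac} and maps onto
$\Lambda^2H$. The kernel is generated by $[\ell]$, because $\ell$ has intersection
number $1$ with the divisor $o+X^{(2)}$. So $Z=Z_1-Z_2+m\ell$ is homologically
trivial for some $m\in\Z$, and $\pi_*Z$ is algebraically equivalent to $X-X^-$.

We have $\hh(Y)=\Sym^3\hh(X)=\Sym^3\hh_1(X)\oplus M'$, where $M'$ is a sum of
summands of $\hh(X^2)\otimes\LL^n$ with $n\geq0$. As $X^2$ is a surface, the
functors $\Griff_1$ and $H_3/N$ vanish on $M'$. The morphism
$\Sym^3\hh_1(X)\to\hh_3(J)$ induced by $\pi$ is bijective on homology, so it is an
isomorphism by (\ref{split}). Therefore $\pi$ induces isomorphisms
$$
\Griff_1(Y)\otimes\Q\cong\Griff_1(\hh_3(J)),\qquad
H_3(Y;\Q)/N(Y)\cong H_3(J;\Q)/N(J).
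$$
The first sends $Z$ to $2c(X)=0$, so $Z$ has finite order in $\Griff_1(Y)$. Products
of three loops show that $H_3(Y;\Z)\to\Lambda^3H$ is onto. So the second gives
$\JJ(Y)/A(Y)\cong\JJ(J)/A(J)$. If $n\nu(X)\in A(J)$, it follows from Lemma
\ref{threefold} that $nZ$ is algebraically trivial, and hence so is $n(X-X^-)$.
The converse is clear.
\end{proof}

\section{The periods of cyclic trigonal curves}
In this section $C$ is either a Picard curve, so that $g=3$, or a curve
\begin{equation}\label{genus4}
y^3=f_1(x)/f_2(x),
\end{equation}
where $f_1,f_2$ are cubics with six distinct roots in all, so that $g=4$. Let
$\sigma(x,y)=(x,\omega y)$. We write $\OO=\Z[\omega]$, $K=\Q(\omega)$ and
$\rho=\omega-\bar\omega=\sqrt{-3}$. Multiplication by $\omega$ on $E=\C/\OO$ has the
three fixed points $0,\pm\rho^{-1}$.

\subsection{A homology basis}
The automorphism $\sigma$ has $g+2$ fixed points. It acts on the tangent line by
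$\omega$ at the zeros of $y$ and by $\bar\omega$ at the poles. Give these points
the signs $+$ and $-$ respectively, and order them so that the signs read
$$
(+,+,-,+,+)\qquad\text{or}\qquad(+,+,-,+,-,-).
$$
On the $x$-sphere take $g-1$ nested circles, enclosing the first $2,3,\ldots,g$
branch points. The sum of the signs inside each circle is prime to $3$, so its
preimage in $C$ is one separating circle. These preimages cut $C$ into a chain of
pieces $\Sigma_1,\ldots,\Sigma_g$.

Collapse each boundary circle of $\Sigma_k$ to a point. We get a cyclic triple
cover of a sphere with three branch points. Their signs add up to $0$ modulo $3$,
so they all equal $\varepsilon_k=(-1)^{k-1}$. This cover is equivariantly
homeomorphic to $E$ by a map of degree $\varepsilon_k$. We thus obtain a smooth map
$p_k:C\to E$ of degree $\varepsilon_k$ with $p_k\sigma=\omega p_k$, which sends the
components of $C\setminus\Sigma_k$ to distinct fixed points. After translations by
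fixed points, we may assume that every $p_k$ sends the circle
$\Sigma_2\cap\Sigma_3$ to $0$.

The map $p=(p_1,\ldots,p_g):C\to E^g$ induces an isomorphism on $H_1$. We use it to
identify $H$ with $\OO^g$, the space $H_\R$ with $\C^g$, and the real torus $J$
with $E^g$. Then $\sigma$ acts as $\omega$. The words linear and antilinear will
refer to this complex structure on $H_\R$, which is not that of $J$. If
$e_1,\ldots,e_g$ is the standard basis, then
$$
\theta=\theta_1+\cdots+\theta_g,\qquad
\theta_k=\varepsilon_k\,e_k\wedge\omega e_k .
$$
Let $D\subset\JJ(J)$ be the subtorus spanned by
$\theta\wedge H+(\Lambda^3H)^\sigma$.

\begin{prop}\label{model}
After changing the signs of $p_2$ and $p_3$ if necessary, we have modulo $D$
$$
\nu(C)\equiv
\begin{cases}
(\rho^{-1}e_2)\wedge\theta_1 & \text{if }g=3,\\
(\rho^{-1}e_2)\wedge\theta_1+(\rho^{-1}e_3)\wedge\theta_4 & \text{if }g=4.
\end{cases}
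$$
\end{prop}
\begin{proof}
Base $u$ at a fixed point $o$ of $\sigma$. The maps $u$ and $p'=p-p(o)$ are
equivariant and agree on $H_1$. Hence $u-p'$ has a unique lift $w:C\to H_\R$ with
$w(o)=0$, and $w$ is equivariant. So the homotopy $p'+sw$, $0\leq s\leq1$, has
$\sigma$-invariant volume. By (\ref{homotopy}) we get
$\nu(u)\equiv\nu(p')\equiv\nu(p)$ modulo $D$.

Let $E_k\subset E^g$ be the $k$-th coordinate torus, oriented so that its class is
$\theta_k$. The map $p$ sends $\Sigma_1,\Sigma_2,\Sigma_3$ with degree one onto
$E_1+a$, $E_2$, $E_3$, where $a=\pm\rho^{-1}e_2$. If $g=4$, it sends $\Sigma_4$
onto $E_4+b$, where $b=\pm\rho^{-1}e_3$. The difference between $p_*C$ and the sum
of these tori bounds a chain in their union, and such a chain has volume zero.
Each oriented torus $E_k$ is preserved by $-1$. Therefore
$\nu(p)=2a\wedge\theta_1$ if $g=3$, and
$\nu(p)=2a\wedge\theta_1+2b\wedge\theta_4$ if $g=4$. Finally $2a=-a$ and $2b=-b$.
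\end{proof}

\subsection{The periods and the invariant classes}
Define a unimodular Hermitian form on $\OO^g$, and linear forms $\xi_r$ on $\C^g$,
by
$$
h(z,r)=\sum_k\varepsilon_kz_k\bar r_k,\qquad \xi_r(z)=h(z,r).
$$
The $\xi_r$, $r\in\C^g$, make up the $\omega$-eigenspace of $\sigma^*$ on
$H^1(C;\C)$, and $i\int_C\xi_r\wedge\bar\xi_s=\sqrt3\,h(s,r)$. This eigenspace is
the orthogonal sum of its holomorphic part, which is positive, and its
antiholomorphic part, which is negative. This proves the following.

\begin{lem}\label{period}
There is a maximal positive subspace $V\subset\C^g$ such that $H^{1,0}(C)$ is
spanned by the $\xi_r$ with $r\in V$ and the $\bar\xi_r$ with $r\in V^\perp$. The
complex structure $\mathsf j$ of $J$ is $i$ on $V$ and $-i$ on $V^\perp$.
\end{lem}

The subspace $V$ is a plane in both cases. We next use a theorem of Schoen
\cite{Sc}: if $K$ acts on an abelian fourfold $W$ with signature $(2,2)$, then the
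Weil classes $\Lambda^4_KH^1(W;\Q)\subset H^4(W;\Q)$ are algebraic. For Picard
curves, the lemma below is contained in \cite{LS-2}.

\begin{lem}\label{invariant}
We have $D\subset A(J)$, and $c(C)$ is zero in $\Griff_1(J)\otimes\Q$.
\end{lem}
\begin{proof}
Let $\Delta=dz_1\wedge\cdots\wedge dz_g$, and identify $H_3(J)$ with
$H^{2g-3}(J)$. If $g=3$, the $\sigma$-invariants are spanned by $\Delta$ and
$\bar\Delta$. Let $\omega$ act on $J\times E$ by $(\sigma,\bar\omega)$. The
signature is $(2,2)$, and the complex span of the Weil classes has the basis
$\Delta\wedge d\bar z$, $\bar\Delta\wedge dz$. As correspondences from $E$ to $J$,
they map $H_1(E;\Q)$ onto the invariants.

If $g=4$, the invariants are spanned by the $\Delta\wedge d\bar z_k$ and their
conjugates. Now $J$ itself has signature $(2,2)$, and the invariants are spanned by
the products of its Weil classes with $H^1(J;\Q)$. These products arise by
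intersecting a fixed $2$-cycle with families of divisors.

In both cases $(\Lambda^3H)^\sigma\subset N(J)$, so $D\subset A(J)$ by
(\ref{hodge}). If $u$ is based at a fixed point, then $c(C)$ lies in
$\CH_1(\hh_3(J)^\sigma)$, and Lemma \ref{motive} applies.
\end{proof}

\section{The harmonic volumes of Picard curves}
We now take $g=3$ and prove the main theorem.

\begin{thm}\label{main}
Let $C$ be a Picard curve and $J$ its Jacobian.
\begin{enumerate}
\item The order of $C-C^-$ in $\Griff_1(J)$ is $1$ or $3$.
\item If there is a morphism $C\to E$ of degree $\equiv 1\bmod 3$, then $C$ is
algebraically equivalent to $C^-$.
\item If $J$ is not of CM type, then the converse of $(2)$ holds.
\end{enumerate}
\end{thm}

The proof needs a formula for $2I$ and a description of the transcendental lattice.

\subsection{The harmonic volume}
For $a,b\in\C^3$ put $\Omega_{a\otimes b}=\Delta(a,\cdot,\cdot)\wedge\bar\xi_b$,
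where $\Delta=dz_1\wedge dz_2\wedge dz_3$. This $3$-form is $\C$-bilinear in $a$
and $b$. So $\Omega_Q$ is defined for every tensor, or matrix,
$Q=\sum q_{jk}\,e_j\otimes e_k$. We set
$$
t_Q=\tfrac13(\Omega_Q+\overline{\Omega}_Q),\qquad \tr_hQ=q_{11}-q_{22}+q_{33}.
$$
For a linear form $\xi$, let $Q\xi=\sum q_{jk}\,\xi(e_k)e_j$. Expanding the wedge
product and using $\bar\xi_b(z)=\xi_z(b)$, we find
\begin{equation}\label{evaluate}
\Omega_Q(z\wedge\omega z\wedge w)=\rho\,\Delta(Q\xi_z,z,w)\qquad(z,w\in\C^3).
\end{equation}
Let $S(R)$ denote the symmetric $3\times3$ matrices over a ring $R$.

\begin{thm}\label{volume}
The classes in $H^3(J;\Z)$ which annihilate $\theta\wedge H$ and
$(\Lambda^3H)^\sigma$ are the $t_Q$ with $Q\in S(\OO)$ and
$\tr_hQ\equiv0\bmod\rho$. On them,
$$
2I(t_Q)=\frac{q_{13}+\bar q_{13}}{3}\mod\Z .
$$
In particular, $2I(t_Q)=0$ if and only if $q_{13}\equiv0\bmod\rho$.
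\end{thm}
\begin{proof}
A real $3$-form annihilates $(\Lambda^3H)^\sigma$ exactly when it does not involve
$\Delta$ and $\bar\Delta$, that is, when it is $t_Q$ for a unique complex matrix
$Q$. For $\{j,k,l\}=\{1,2,3\}$, formula (\ref{evaluate}) gives
\begin{equation}\label{offdiagonal}
\Omega_Q(\theta_k\wedge\lambda e_l)=\operatorname{sgn}(j,k,l)\,\rho\,q_{jk}\lambda .
\end{equation}
So $t_Q$ annihilates $\theta\wedge H$ exactly when $Q$ is symmetric. For cube roots
of unity $\lambda_k$ we have $\bar\lambda_k/\lambda_k=\lambda_k$, whence
\begin{equation}\label{diagonal}
\Omega_Q(\lambda_1e_1\wedge\lambda_2e_2\wedge\lambda_3e_3)
=\lambda_1\lambda_2\lambda_3\sum_k\varepsilon_kq_{kk}\lambda_k .
\end{equation}
The elements in (\ref{offdiagonal}), with $\lambda\in\OO$, and those in
(\ref{diagonal}) generate $\Lambda^3H$. The set of values of $\Omega_Q$ on them is
stable under multiplication by $\omega$. A complex number $\mu$ satisfies
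$\mu\lambda+\overline{\mu\lambda}\in3\Z$ for all $\lambda\in\OO$ if and only if
$\mu\in\rho\OO$. Thus $t_Q$ is integral if and only if all these values lie in
$\rho\OO$. For (\ref{offdiagonal}) this says that $q_{jk}\in\OO$. For
(\ref{diagonal}), varying one $\lambda_k$ gives $q_{kk}\in\OO$, and what remains is
$\tr_hQ\in\rho\OO$.

These classes vanish on $D$. By (\ref{offdiagonal}),
$\Omega_Q(\theta_1\wedge\rho^{-1}e_2)=q_{31}$. The formula for $2I$ now follows from
Proposition \ref{model}.
\end{proof}

\subsection{The transcendental lattice}
Write $V^\perp=\C v$ in Lemma \ref{period}. We call $[v]\in\PP^2(\C)$ the period
point of $C$. It lies in the ball $h(v,v)<0$. Let $\Hg$ be the Hodge group of $J$,
the smallest algebraic group over $\Q$ whose real points contain the circle
$\{e^{s\mathsf j}\}_{s\in\R}$. It is a connected reductive subgroup of the unitary
group $U(h)$, so $\Hg(\C)\subset GL_3(\C)$. It is a torus if and only if $J$ is of
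CM type.

Let $T\subset H^3(J;\Z)$ be the annihilator of $N(J)$. A point of $\JJ(J)$ lies in
$A(J)$ if and only if it is killed by $T$. By Lemma \ref{invariant} and Theorem
\ref{volume}, we have $T\otimes\Q=\{t_Q: Q\in\TT\}$ for a subspace
$\TT\subset S(K)$. This is a $K$-subspace, since $\sigma^*t_Q=t_{\omega Q}$. Let
$\TT_\C\subset S(\C)$ be its complex span.

The form $\Omega_{v\otimes v}$ is holomorphic on $J$ by Lemma \ref{period}. Hence
$v\otimes v\in\TT_\C$. For unitary $\gamma$ we have
$(\gamma^{-1})^*\Omega_{a\otimes b}=\det(\gamma)^{-1}\Omega_{\gamma a\otimes\gamma b}$.
As $T\otimes\Q$ is a Hodge substructure, $\TT_\C$ is stable under the natural action
of $\Hg(\C)$ on symmetric tensors.

\begin{lem}\label{constraints}
Let $Q\in\TT_\C$.
\begin{enumerate}
\item If $z\wedge\omega z$ is a real linear combination of Hodge classes, then
$Q\xi_z\in\C z$.
\item If $r\in K^3$ and $r\perp v$, then $Q\xi_r=0$.
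\end{enumerate}
\end{lem}
\begin{proof}
By (\ref{hodge}), $\Omega_Q$ annihilates $\beta\wedge H_\R$ for every Hodge class
$\beta$. So (1) follows from (\ref{evaluate}).

In (2) we may assume $r\neq0$, so $h(r,r)>0$. The line $\C r$ is stable under
$\mathsf j$. Hence $r\wedge\omega r$ is a Hodge class, and $Q\xi_r\in\C r$. It
remains to prove that $\xi_r(Q\xi_r)=0$. Take a basis $a_1,a_2\in K^3$ of $r^\perp$
and put $\delta=(1-\sigma)(a_1\wedge a_2)$. The image of $1-\sigma$ on
$\Lambda^2_\R(r^\perp)$ is isomorphic to $\Lambda^2_\C(r^\perp)$. Since
$v\in r^\perp$, the map $e^{s\mathsf j}$ has determinant $1$ on $r^\perp$. So
$\delta$ is a Hodge class. The $2$-forms $\xi_a\wedge\bar\xi_b$ are
$\sigma$-invariant and vanish on $\delta$. Therefore
$$
0=\Omega_Q(\delta\wedge r)=(1-\omega^2)\,\Delta(Q\xi_r,a_1,a_2),
$$
which says that $Q\xi_r\in r^\perp$.
\end{proof}

\begin{lem}\label{transcendental}
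The space $\TT_\C$ is spanned by the tensors $z\otimes z$ with $[z]\in Z(C)$, where
$Z(C)\subset\PP^2(\C)$ is as follows.
\begin{enumerate}
\item If $J$ is of CM type, then $[v]$ is algebraic and $Z(C)$ is the set of its
conjugates over $K$.
\item If $J$ is not of CM type and $v\perp r$ for a nonzero $r\in K^3$, then $Z(C)$
is the line $\xi_r=0$.
\item Otherwise $Z(C)=\PP^2(\C)$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\Hg$ is a torus. The line $\C v$ is an eigenspace of $\mathsf j$, so
it is a weight space of $\Hg$. Hence it is algebraic, and its conjugates
$\C v_1,\ldots,\C v_n$ over $K$ are weight spaces. The group $\Hg(\R)$ commutes with
$\mathsf j$ and is therefore compact. It acts on the $v_k$ by distinct unitary
characters. So the $v_k$ are mutually orthogonal, and none is isotropic because
$v^\perp$ is positive. Moreover each $v_k\wedge\omega v_k$ is fixed by $\Hg(\R)$, so
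it is a real combination of Hodge classes. The orthogonal complement of the span of
the $v_k$ is defined over $K$ and is orthogonal to $v$. The two parts of Lemma
\ref{constraints} now show that $\TT_\C$ lies in the span of the $v_k\otimes v_k$.
Equality holds because $\TT_\C$ is defined over $K$ and contains $v\otimes v$.

Suppose that $\Hg$ is not a torus, and let $\Hg'$ be its derived group. Then
$\Hg'(\C)$ is $SL_3$, or $SO_3$, or $SL_2$ acting on a plane and fixing a line. The
normalizer of $SO_3$ is $\C^*\cdot SO_3$. It contains no element with eigenvalues
$e^{is},e^{is},e^{-is}$ for general $s$, so $SO_3$ does not occur. A nonzero
$r\in K^3$ orthogonal to $v$ spans a line stable under $\Hg$. If $\Hg'(\C)=SL_3$,
there is no such $r$, and $\TT_\C=S(\C)$ by irreducibility.

If $\Hg'(\C)=SL_2$, the fixed line is spanned by some $r\in K^3$, and it is the only
line stable under $\Hg$. Being stable under $\mathsf j$, it is $\C v$ or is
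orthogonal to $v$. In the first case $\Hg$ would act by scalars on $\C v$ and on
$v^\perp$, and would be a torus. So $r\perp v$. By Lemma \ref{constraints}(2),
$\TT_\C$ is contained in $\Sym^2(r^\perp)$. This is an irreducible $SL_2$-module, so
we have equality.
\end{proof}

\subsection{The order of the Ceresa cycle}
Over $\OO/\rho=\F_3$, the forms $x_1x_3+c(x_1^2-x_2^2+x_3^2)$ with $c\in\F_3$ are,
up to sign,
\begin{equation}\label{pairs}
x_1x_3,\qquad (x_1+x_3)^2-x_2^2,\qquad (x_1-x_3)^2-x_2^2 .
\end{equation}
Their six linear factors are $x_1$, $x_3$ and $x_1\pm x_2\pm x_3$. Up to sign, these
are exactly the reductions of the $\xi_r$ with $r\in\OO^3$ and
$h(r,r)\equiv1\bmod3$. The six lines cover $\PP^2(\F_3)$.

\begin{prop}\label{conic}
The order of $C-C^-$ in $\Griff_1(J)$ is $1$ if some quadratic form over $\OO$
vanishes on $Z(C)$ and is congruent modulo $\rho$ to one of the forms
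$(\ref{pairs})$. Otherwise the order is $3$.
\end{prop}
\begin{proof}
By Lemma \ref{invariant} and Proposition \ref{criterion}, the order is that of
$\nu(C)$ modulo $A(J)$. It divides $3$ by Proposition \ref{model}, and it is $1$
exactly when $2I$ vanishes on $T$.

The module $L=\TT\cap S(\OO)$ is a direct summand of $S(\OO)$. Let
$\bar L\subset S(\F_3)$ be its reduction. By Theorem \ref{volume}, $2I$ vanishes on
$T$ if and only if $q_{13}$ vanishes on $\bar L\cap\ker(\tr_h)$. This means that
$q_{13}+c\tr_h$ vanishes on $\bar L$ for some $c\in\F_3$. Since $L$ is a summand,
the linear forms vanishing on $\bar L$ are the reductions of those vanishing on $L$.
Evaluation at $x\otimes x$ identifies linear forms on $S(\OO)$ with quadratic forms
over $\OO$. By Lemma \ref{transcendental}, those vanishing on $L$ correspond to
those vanishing on $Z(C)$.
\end{proof}

When $J$ is of CM type, the condition is simply that the period point lies on such
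a conic.

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is contained in Proposition \ref{conic}. For the other parts, note that a
vector $r\in\OO^3$ with $r\perp v$ gives a holomorphic map $\xi_r:J\to E$. It sends
$\theta$ to $h(r,r)[E]$, so its restriction to $C$ has degree $h(r,r)$.

(2) We first find $r\in\OO^3$ with $r\perp v$ and $h(r,r)\equiv1\bmod3$. The given
morphism induces a holomorphic $1$-form on $J$ with periods in $\OO$. By Lemma
\ref{period} it is $\xi_r+\mu\bar\xi_v$ with $r\perp v$ and $\mu\in\C$. If
$\mu=0$, then $r$ is as required. If $\mu\neq0$, the antilinear part $\mu\bar\xi_v$
has periods in $K$, so we may take $v$ to be a primitive vector of $\OO^3$. Its
reduction lies on one of the six lines. That line lifts to a line over $\OO$
through $[v]$, which again gives $r$.

Now $\xi_r$ vanishes on $Z(C)$ and reduces to a factor of one of the forms
(\ref{pairs}). Multiply it by any lift of the other factor, and apply Proposition
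\ref{conic}.

(3) Suppose that $C$ is algebraically equivalent to $C^-$. Then $Z(C)$ lies on a
conic as in Proposition \ref{conic}. As $J$ is not of CM type, $Z(C)$ is a line
$\xi_r=0$, with $r\in\OO^3$ primitive and $r\perp v$. By Gauss's lemma, $\xi_r$
divides the quadratic form over $\OO$. Hence it reduces to one of the six factors,
and $h(r,r)\equiv1\bmod3$.
\end{proof}

\begin{cor}\label{family}
The Picard curves $C$ which are algebraically equivalent to $C^-$ are dense among
all Picard curves in the classical topology. They include the non-isotrivial family
$$
y^3=\bigl((x+\lambda)^2-9\bigr)(3\lambda x^2-8x+\lambda),\qquad
\lambda(\lambda^2-4)(3\lambda^2-16)\neq0 .
$$
\end{cor}
\begin{proof}
Picard curves have two moduli. By Torelli's theorem the period map to the ball has
discrete fibres, so it is open. The vectors $r\in e_1+3\OO^3$ satisfy
$h(r,r)\equiv1\bmod3$ and have dense image in $\PP^2(\C)$. So the union of the lines
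$\xi_r=0$ is dense in the ball. This proves the first assertion.

The quadratic $3\lambda x^2-8x+\lambda$ has discriminant $4(16-3\lambda^2)$ and takes
the value $3(\lambda\mp2)^3$ at $x=\pm3-\lambda$. Hence the displayed curves are
smooth. Put
$$
P_+=(x+1)^3(x+\lambda-3),\qquad P_-=(x-1)^3(x+\lambda+3).
$$
These polynomials are coprime, and $P_+-P_-=2(3\lambda x^2-8x+\lambda)$. It follows
that
$$
s=P_+/P_-,\qquad w=(x^2-1)y/P_-
$$
satisfy $s(s-1)=2w^3$, which is an equation for $E$. The function $s$ has degree
$12$ on $C$ and degree $3$ on $E$. So $C\to E$ has degree $4$, and Theorem
\ref{main} applies. At $\lambda=2$ the equation becomes
$y^3=2(x-1)^2(x+5)(3x-1)$, a quartic with one ordinary cusp. Its stable reduction is
singular, so the family is not isotrivial.
\end{proof}

\begin{cor}\label{BScurve}
For the curve $y^3=x^4+x$, the order of $C-C^-$ in $\Griff_1(J)$ is $3$.
\end{cor}
\begin{proof}
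Let $\zeta=e^{2\pi i/9}$ and $\tau(x,y)=(\zeta^3x,\zeta y)$. Then $\tau^3=\sigma$,
so $H$ is a $\Z[\zeta]$-module of rank one and $J$ is of CM type. The set $Z(C)$
consists of the three eigenlines of $\tau$. Hence $\TT$ is the kernel of
$\tau\otimes1-1\otimes\tau$. For each $z\in\OO^3$ it contains
$$
Q_z=\tau^2z\otimes z+\tau z\otimes\tau z+z\otimes\tau^2z .
$$
Modulo $\rho$, the isometry $\tau$ has order $3$. So it cyclically permutes the
three lines of norm $-1$, which are spanned by $e_2$ and $e_1\pm e_3$. As $z$ runs
through these three vectors, $\tr_hQ_z\equiv-1$, while the entry $q_{13}$ of $Q_z$
takes all three values in $\F_3$. A difference of two of them gives a class in $T$ on
which $2I$ is not zero.
\end{proof}

\section{Curves of genus four and curves without automorphisms}
This section proves the second theorem of the introduction.

\begin{thm}\label{further}
There are infinitely many curves $X$ of each of the following kinds such that $X$
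is algebraically equivalent to $X^-$:
\begin{enumerate}
\item non-hyperelliptic curves of genus $4$;
\item curves of genus $3$ with trivial automorphism group.
\end{enumerate}
\end{thm}

In both cases we use a family in which $\nu(X)$ is congruent modulo $A(J)$ to a fixed
sum $\sum a_k\wedge\beta_k$, with $3a_k=0$ in $J$ and $\beta_k\in\Lambda^2H$. This sum
depends only on the $\beta_k$ modulo $3$. By (\ref{hodge}), it lies in $A(J)$ whenever
each $\beta_k$ is congruent modulo $3$ to an integral Hodge class. The following lemma
supplies such members of the family. It adds a congruence condition to the usual
density argument for Noether--Lefschetz loci; compare \cite{CP}.

\begin{lem}\label{density}
Let $\mathbf G\subset Sp(H_\Q)$ be a simply connected semisimple group over $\Q$. Let
$\DD$ be a complex submanifold of the Siegel space of $H$ which is an orbit of
$\mathbf G(\R)$. Let $\DD_0\subset\DD$ be a smooth complex curve along which
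$\beta_1,\ldots,\beta_m\in\Lambda^2H$ are Hodge classes. Suppose that, for some
$x_0\in\DD_0$, the translates of $T_{x_0}\DD_0$ by the stabilizer of $x_0$ span
$T_{x_0}\DD$. Then every locally closed smooth complex hypersurface $S\subset\DD$
has a dense set of points at which each $\beta_k$ is congruent modulo $3$ to an
integral Hodge class.
\end{lem}
\begin{proof}
Let $x\in S$. By hypothesis there is $\gamma_\infty\in\mathbf G(\R)$ such that
$\gamma_\infty\DD_0$ meets $S$ transversally at $x$. By weak approximation
\cite[Theorem 7.8]{PR}, there is $\gamma\in\mathbf G(\Q)$ arbitrarily close to
$\gamma_\infty$ which preserves $H\otimes\Z_3$ and is congruent to $1$ modulo $3$.
Here $\Z_3$ denotes the $3$-adic integers. Then $\gamma\DD_0$ meets $S$ near $x$,
and the $\gamma\beta_k$ are Hodge classes there. Choose an integer $n\equiv1\bmod3$
which clears their denominators. Then $n\gamma\beta_k\equiv\beta_k\bmod3$.
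\end{proof}

\begin{proof}[Proof of Theorem \ref{further}(1)]
Take the curves (\ref{genus4}). They are trigonal, so they are not hyperelliptic by
the Castelnuovo--Severi inequality. Let $\mathbf G=SU(h)$, and let $\DD$ be the
$4$-dimensional domain of positive planes $V\subset\C^4$. The curves have three
moduli. By Torelli's theorem, near a general curve their periods fill a smooth
hypersurface of $\DD$. The planes with $e_1\in V$ and $e_4\in V^\perp$ form a disc
$\DD_0$, along which $\theta_1$ and $\theta_4$ are Hodge classes. The stabilizer of a
point contains $SU(2)\times SU(2)$ and acts irreducibly on the tangent space. So Lemma
\ref{density} applies. With Proposition \ref{model} and Lemma \ref{invariant}, it
gives $\nu(C)\in A(J)$ for a dense set of these curves. We conclude by Proposition
\ref{criterion}.
\end{proof}

For (2) we use dihedral covers. Their quotients have real multiplication, as in
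\cite{E}. A one-parameter family of such quotients, for the same group as ours,
appears in \cite{LS-2}.

Let $G$ be the group of order $18$ of permutations of $\Z/9\Z$ generated by
$\tau(k)=k+1$ and the reflections $s_a(k)=a-k$. Consider the $G$-covers
$\widetilde X\to\PP^1$ with five branch points and monodromy
$$
(s_0,\ s_0,\ \tau^3,\ s_1,\ s_4).
$$
These elements generate $G$ and have product $1$. Moving the branch points gives a
family over a connected finite \'etale cover $\HH$ of $\mathcal M_{0,5}$. Put
$X=\widetilde X/\langle s_0\rangle$. This is the cover of degree $9$ whose sheets are
$\Z/9\Z$, and it has genus $3$ by the Riemann--Hurwitz formula. The residue classes
modulo $3$ define an intermediate triple cover with four simple branch points, which
is rational. So $X$ is trigonal and not hyperelliptic.

The two-dimensional irreducible representations of $G$ are $W_1,\ldots,W_4$, where
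$\tau$ has eigenvalues $\zeta^{\pm k}$ on $W_k$ and $\zeta=e^{2\pi i/9}$. The
multiplicity of $W_k$ in $H_1(\widetilde X;\C)$ is the sum of the codimensions of the
fixed spaces of the five local monodromies, minus $4$. It is $2$ for $k=1,2,4$ and $0$
for $k=3$. The trivial representation does not occur, and the sign representation has
no $s_0$-invariants.

Let $\pi:\widetilde X\to X$ be the quotient map and put
$\alpha=\pi_*\tau\pi^*\in\End(J)$. Then $\alpha\pi_*=\pi_*(\tau+\tau^{-1})$. So
$\alpha$ is self-adjoint, and $H_\R$ is the orthogonal sum of three planes
$U_1,U_2,U_4$, where $\alpha$ acts on $U_k$ by $\zeta^k+\zeta^{-k}$. Thus $H_\Q$ has
dimension $2$ over the totally real cyclic cubic field $F=\Q[\alpha]$. The lines
$\Lambda^2U_k$ have the same real span as the Hodge classes $(f\otimes1)\theta$,
$f\in F$. Hence $\sum_k\Lambda^2U_k\wedge H_\R$ spans a subtorus $D_F$ with
$$
\theta\wedge J\subset D_F\subset A(J).
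$$

\begin{lem}\label{dihedral}
The class $c(X)$ is zero in $\Griff_1(J)\otimes\Q$, and $\nu(X)$ has finite order
modulo $D_F$.
\end{lem}
\begin{proof}
With complex coefficients, $\hh_1(J)=M_1\oplus M_2\oplus M_4$ according to the
eigenvalues of $\alpha$. The projector of $\hh_3(J)=\Sym^3\hh_1(J)$ onto
$M_1\otimes M_2\otimes M_4$ is Galois invariant, so it is rational. Let $M$ be the
complementary summand. Its real homology is $\sum_k\Lambda^2U_k\wedge H_\R$.

Embed $\widetilde X$ in its Jacobian $\widetilde J$ by a divisor $e$ of degree one, a
multiple of which is canonical. Embed $X$ by $\pi_*e$, so that
$\pi_*c(\widetilde X)=2c(X)$. The automorphism $\tau$ moves $\widetilde X$ by a
torsion translation, and such translations act trivially on rational Chow groups. So
$c(\widetilde X)$ is $\tau$-invariant. Let $\widetilde M_k$ be the
$\zeta^k$-eigensummand of $\hh_1(\widetilde J)$. Then $c(\widetilde X)$ lies in the
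sum of the images of $\widetilde M_k\otimes\widetilde M_l\otimes\widetilde M_m$ with
$k+l+m\equiv0\bmod9$. The map $\pi_*$ sends $\widetilde M_{\pm k}$ to $M_k$ for
$k=1,2,4$, and kills the other summands. No sum $\pm1\pm2\pm4$ is divisible by $9$.
Hence $c(X)\in\CH_1(M)$. The first assertion follows from Lemma \ref{motive}. The
second follows by applying $\Phi$, since $X-X^-=2c(X)$ up to torsion.
\end{proof}

We trivialize $H$ over the universal cover $\widetilde\HH$ of $\HH$. The periods lie in
the space $\DD$ of polarized complex structures commuting with $F$. It is a product of
three half planes, one for each $U_k$, and is an orbit of $\mathbf G(\R)$ for
$\mathbf G=\mathrm{Res}_{F/\Q}SL_2$.

\begin{lem}\label{degeneration}
The period map $\widetilde\HH\to\DD$ has generic rank $2$. There are
$\beta\in\Lambda^2H$ and $a\in\frac13H/H$ such that $\nu(X)\equiv a\wedge\beta$ modulo
$D_F$ on all of $\widetilde\HH$. For a suitable identification of the three half
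planes, $\beta$ is a Hodge class along the diagonal of $\DD$.
\end{lem}
\begin{proof}
Let the last two branch points come together, and take the limit of $X\to\PP^1$ as an
admissible cover \cite{HM}. The base breaks into two lines, with monodromies
$(s_0,s_0,\tau^3,\tau^{-3})$ and $(\tau^3,s_1,s_4)$. The nodes of the limit correspond
to the residue classes $\bar0,\bar1,\bar2$ modulo $3$. The components over the first
line correspond to the orbits $\bar0$ and $\bar1\cup\bar2$. They have genus $1$ and
$2$, and we call them $X_1$ and $X_2$. The components over the second line correspond
to $\bar0\cup\bar1$ and $\bar2$, and both are rational. So the dual graph is a tree,
and the stable model consists of $X_1$ attached to $X_2$ at one point $q\in X_2$.

The cover $X_2\to\PP^1$ is Galois with group $S_3$. The subgroup of order $3$ fixes
$q$, and the quotient by it is a double cover with two branch points, hence rational.
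The hyperelliptic involution of $X_2$ is central, so the conjugate point $q'$ is also
fixed. Thus $3q$ and $3q'$ are linearly equivalent. Put $a=q-q'$ and $\beta=[X_1]$.

A curve of genus $2$ has finitely many automorphisms. So $X_2$ varies in moduli with
the cross-ratio of the four points on the first line. The closure of the image of $\HH$
in $\overline{\mathcal M}_3$ is irreducible and contains a curve in the boundary. It
therefore has dimension $2$, and the first assertion follows from Torelli's theorem.

After a base change, we have a regular semistable family with a section over a disc,
whose special fibre is a tree formed by $X_1$, $X_2$ and rational curves. The Jacobians
extend to a smooth family of abelian varieties with special fibre $X_1\times J(X_2)$.
The Abel--Jacobi map extends to the total space, since abelian varieties contain no
rational curves. So $\nu$ extends continuously to the centre of the disc. Up to
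translation, the limiting cycle is the sum of $X_2$, embedded by a Weierstrass point
$w$, and the translate of $X_1$ by $q-w$. The first curve is preserved by $-1$. Hence
the limit of $\nu$ is $2(q-w)\wedge\beta=a\wedge\beta$ modulo $\theta\wedge J$. By Lemma
\ref{dihedral}, $\nu$ modulo $D_F$ is a continuous function on $\widetilde\HH$ with
countably many values. So it is constant, and it equals its limit.

Finally, $F$-lines in $H_\Q$ are isotropic and $H_1(X_1;\Q)$ is not. Thus
$H_\Q=H_1(X_1;\Q)\otimes F$, which identifies each $U_k$ with $H_1(X_1;\R)$. The
limiting complex structure commutes with $F$ and preserves $H_1(X_1;\R)$, so it is the
same on the three planes. This identifies the three half planes. Along the diagonal the
complex structure preserves $H_1(X_1;\R)$, so $\beta$ is a Hodge class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{further}(2)]
We first show that a general $X$ in the family has trivial automorphism group. Let
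$\phi\in\End(H_\Q)\setminus F$, and decompose it into blocks $U_l\to U_k$. The Galois
group of $F$ permutes the indices cyclically. If an off-diagonal block is not zero, then
neither are its conjugates. A complex structure in $\DD$ which commutes with $\phi$ is
then determined by its restriction to $U_1$. If $\phi$ is $F$-linear, then no diagonal
block is scalar, and at most one point of $\DD$ commutes with $\phi$. In both cases
$\phi$ is holomorphic only on a locus of dimension at most $1$. By Lemma
\ref{degeneration}, a very general $X$ has $\End(J)\otimes\Q=F$. Its automorphisms act
on $J$ by $\pm1$, and $-1$ is excluded because $X$ is not hyperelliptic. So the
automorphism group is trivial on a dense open subset of $\HH$.

In this subset choose a small ball which the period map embeds as a hypersurface of
$\DD$. The stabilizer $SO(2)^3$ of a point on the diagonal rotates the three factors
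independently. So Lemma \ref{density} applies to the diagonal and the class $\beta$. At
a dense set of points of the ball we get $a\wedge\beta\in A(J)$, and hence
$\nu(X)\in A(J)$ by Lemma \ref{degeneration}. By Lemma \ref{dihedral} and Proposition
\ref{criterion}, each of these curves $X$ is algebraically equivalent to $X^-$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B-1} A. Beauville, \emph{Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne},
Math. Ann. \textbf{273} (1986), 647--651.
\bibitem{B-2} A. Beauville, \emph{A non-hyperelliptic curve with torsion Ceresa class},
C. R. Math. Acad. Sci. Paris \textbf{359} (2021), 871--872.
\bibitem{BS} A. Beauville and C. Schoen, \emph{A non-hyperelliptic curve with torsion
Ceresa cycle modulo algebraic equivalence}, Int. Math. Res. Not. (2023), 3671--3675.
\bibitem{BLLS} D. Bisogno, W. Li, D. Litt and P. Srinivasan, \emph{Group-theoretic
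Johnson classes and non-hyperelliptic curves with torsion Ceresa class}, \'Epijournal
G\'eom. Alg\'ebrique \textbf{7} (2023), Art. 8.
\bibitem{Bl} S. Bloch, \emph{Torsion algebraic cycles and a theorem of Roitman},
Compositio Math. \textbf{39} (1979), 107--127.
\bibitem{Ce} G. Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$ in its
Jacobian}, Ann. of Math. \textbf{117} (1983), 285--291.
\bibitem{CTSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and C. Soul\'e, \emph{Torsion dans
le groupe de Chow de codimension deux}, Duke Math. J. \textbf{50} (1983), 763--801.
\bibitem{CP} E. Colombo and G. P. Pirola, \emph{Some density results for curves with
non-simple Jacobians}, Math. Ann. \textbf{288} (1990), 161--178.
\bibitem{DM} C. Deninger and J. Murre, \emph{Motivic decomposition of abelian schemes and
the Fourier transform}, J. Reine Angew. Math. \textbf{422} (1991), 201--219.
\bibitem{E} J. Ellenberg, \emph{Endomorphism algebras of Jacobians}, Adv. Math.
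\textbf{162} (2001), 243--271.
\bibitem{Hain} R. Hain, \emph{The geometry of the mixed Hodge structure on the
fundamental group}, Proc. Sympos. Pure Math. \textbf{46}, Part 2 (1987), 247--282.
\bibitem{H-1} B. Harris, \emph{Harmonic volumes}, Acta Math. \textbf{150} (1983), 91--123.
\bibitem{H-2} B. Harris, \emph{Homological versus algebraic equivalence in a Jacobian},
Proc. Nat. Acad. Sci. U.S.A. \textbf{80} (1983), 1157--1158.
\bibitem{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space
of curves}, Invent. Math. \textbf{67} (1982), 23--86.
\bibitem{J} U. Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity},
Invent. Math. \textbf{107} (1992), 447--452.
\bibitem{Ki} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense},
Math. Ann. \textbf{331} (2005), 173--201.
\bibitem{Ku} K. K\"unnemann, \emph{On the Chow motive of an abelian scheme}, Proc. Sympos.
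Pure Math. \textbf{55}, Part 1 (1994), 189--205.
\bibitem{LS-1} J. Laga and A. Shnidman, \emph{Ceresa cycles of bielliptic Picard curves},
J. Reine Angew. Math. (2025); arXiv:2312.12965.
\bibitem{LS-2} J. Laga and A. Shnidman, \emph{Vanishing criteria for Ceresa cycles},
Compositio Math. (2025); arXiv:2406.03891.
\bibitem{Li} D. Lieberman, \emph{Numerical and homological equivalence of algebraic cycles
on Hodge manifolds}, Amer. J. Math. \textbf{90} (1968), 366--374.
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric products of an algebraic curve}, Topology
\textbf{1} (1962), 319--343.
\bibitem{MS} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer
varieties and the norm residue homomorphism}, Math. USSR Izv. \textbf{21} (1983), 307--340.
\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory},
Academic Press, 1994.
\bibitem{P} M. Pulte, \emph{The fundamental group of a Riemann surface: mixed Hodge
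structures and algebraic cycles}, Duke Math. J. \textbf{57} (1988), 721--760.
\bibitem{QZ} C. Qiu and W. Zhang, \emph{Vanishing results in Chow groups for the modified
diagonal cycles}, Tunis. J. Math. \textbf{6} (2024), 225--247.
\bibitem{Sc} C. Schoen, \emph{Addendum to: Hodge classes on self-products of a variety with
an automorphism}, Compositio Math. \textbf{114} (1998), 329--336.
\bibitem{SS} A. Shnidman and N. Sweeting, \emph{Nonvanishing of modified diagonal classes
via semistable reduction}, arXiv:2612.00336.
\bibitem{T} Y. Tadokoro, \emph{The harmonic volumes of hyperelliptic curves}, Publ. Res.
Inst. Math. Sci. \textbf{41} (2005), 799--820.
\end{thebibliography}

\end{document}
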